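\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\jj}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\val}{Val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
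\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Higher order birationality of adjoint linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $M$ be a big and nef Cartier divisor and $E$ a pseudo-effective divisor on an $n$-dimensional variety $X$. We prove that $|\lceil K_X+E+mM\rceil|$ separates every smoothable subscheme of length $r$ of a dense open set when $m>n+r+3(n+1)\log(n+r)$. The bound cannot be smaller than $n+r-1$, and for reduced subschemes that value suffices. This extends Di Cerbo's birationality theorem to all orders, and lowers its constant from $\binom{n+2}{2}$ to $n+1$.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\cc$. A linear series $|L|$ \emph{separates} a finite subscheme $\xi$ of the smooth locus of $X$ if $H^0(X,L)\to H^0(\xi,L|_\xi)$ is surjective. It is birational exactly when it separates all subschemes of length two of some dense open set. The same condition for length $r$ is birational $(r-1)$-very ampleness \cite{BDELU}. Fujita's conjectures suggest the following.

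\begin{conjecture}\label{conj}
Let $M$ be a big and nef divisor on a smooth projective variety $X$ of dimension $n$. If $m\geq n+r$, then $|K_X+mM|$ separates all subschemes of length $r$ of a dense open subset of $X$.
\end{conjecture}

For surfaces this follows from the work of Beltrametti and Sommese \cite{BS}. In higher dimension, the method of Angehrn and Siu \cite{AS}, see also \cite{Kol}, separates distinct points with bounds quadratic in $n$. Di Cerbo used it to make Pacienza's theorem \cite{Pac} on the Iitaka fibration effective.

\begin{theorem}[Di Cerbo \cite{DC}]\label{dc}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$, $M$ a big and nef Cartier divisor and $E$ a pseudo-effective $\qq$-divisor. If $m>\binom{n+2}{2}$, then $|\lceil K_X+\Delta+E+mM\rceil|$ is birational.
\end{theorem}

In \cite{DC} the divisor $M$ is called integral. It has to be Cartier, as $\oo(1)$ on $\pp(1,1,q)$ shows. Recently Han \cite{Han} found a linear bound for Fujita's freeness conjecture, with applications to point separation and birationality, and a proof of the freeness conjecture appeared in \cite{OAI}.

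Non-reduced subschemes are harder. A point of a log canonical center can be moved into the smooth locus of the center, but a non-reduced subscheme need not be smoothable inside the center. The standard tool for them is the bound $1/n$ of Ein, K\"uchle and Lazarsfeld \cite{EKL} on Seshadri constants. It separates the subschemes of length $r$ supported at a general point when $m>n(n+r-1)$. Any argument which passes through $(r-1)$-jets and a Seshadri bound of order $1/n$ requires $m$ of order $nr$. Our main result removes the factor $n$ in front of $r$.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n$, $M$ a big and nef Cartier divisor and $E$ a pseudo-effective $\qq$-divisor. Let $\delta$ be a positive integer such that $M\cdot C\geq\delta$ for every curve $C$ through a very general point; one can always take $\delta=1$. If $r\geq 1$ and $m$ is a rational number with
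\[
m>\frac{n+r}{\delta}+3(n+\delta)\log(n+r),
\]
then $|\lceil K_X+E+mM\rceil|$ separates all smoothable subschemes of length at most $r$ of a dense open subset of $X$.
\end{theorem}

A subscheme is \emph{smoothable} if it is a flat limit of reduced ones. Curvilinear schemes and local complete intersections are smoothable, and for $n\leq 3$ the word can be omitted, see Remark \ref{three}. We call a Weil $\qq$-divisor pseudo-effective if its sum with any ample $\qq$-divisor is $\qq$-linearly equivalent to an effective one. So a boundary $\Delta$ can be absorbed in $E$, and there is no hypothesis on the singularities.

The coefficient of $r$ is optimal for every $(X,M)$. Indeed, on the general member of a covering family of curves of degree $\delta$ the series separates at most $\delta m+O(1)$ points. On the way to Theorem \ref{main} we obtain the exact bound for reduced subschemes.

\begin{theorem}\label{reduced}
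Let $X$, $M$ and $E$ be as in Theorem \ref{main}. For any rational $m>n+r-1$, the series $|\lceil K_X+E+mM\rceil|$ separates any $r$ distinct points of a dense open subset of $X$. In particular it is birational for $m>n+1$.
\end{theorem}

This fails for $m=n+r-1$, because $\oo_{\pp^n}(r-2)$ does not separate $r$ collinear points. We do not prove Conjecture \ref{conj} in full. For non-reduced subschemes the logarithmic term remains, and for $n\geq4$ so does the smoothability assumption.

For the Iitaka fibration we deduce the following, with the notation of Section \ref{iitaka}. Uniform bounds are now known in greater generality, see \cite{BZ} and \cite{OAI2}, so the point is the size of the constant. In \cite{DC} it is $bN\binom{\kappa+2}{2}$.

\begin{theorem}\label{iit}
Let $X\dashrightarrow Y$ be the Iitaka fibration of a smooth projective variety of Kodaira dimension $\kappa\geq1$. Assume that $K_Y+B_Y$ is pseudo-effective and $M_Y$ is big, and let $m$ be divisible by $bN$. If $m>bN(\kappa+1)$, then $|mK_X|$ defines the Iitaka fibration. If
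\[
m>bN\bigl(\kappa+r+3(\kappa+1)\log(\kappa+r)\bigr),
\]
then the induced series on $Y$ separates all smoothable subschemes of length at most $r$ of a dense open set.
\end{theorem}

The proof of Theorem \ref{main} has three steps. In Section \ref{points} we isolate points of a finite set in a non-klt locus. In Section \ref{interp} we reduce the resulting divisors modulo $p$ and differentiate them. This shows that a curve through a very general point imposes many conditions on sections. In Section \ref{adj} we take a limit of $r$ fat points, and see that it imposes too few conditions to force a curve into the non-klt locus.

The first step combines Helmke's induction on the local discrepancy \cite{Hel} with the specialization argument of \cite{AS}, applied to divisors of basis type \cite{FO}. Closedness by means of flag varieties, finite collections of polytopes, and exponential sums over bases are all used in \cite{OAI}. The way we add valuations comes from Xu and Zhuang \cite{XZ}. Differentiation in the parameters is the idea of \cite{EKL}, Frobenius powers replace jets in \cite{MS}, and colengths are compared with thresholds through initial monomials in \cite{dFEM}. Our proofs do not depend on \cite{Han} or \cite{OAI}.

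\section{Isolated non-klt points}\label{points}
For multiplier ideals and log canonical thresholds we refer to \cite{Laz} and \cite{Kol}. Until the proofs of the main theorems, $X$ is smooth and projective of dimension $n\geq2$, and $M$ is a big and nef divisor on $X$.

Fix $H=H_1+H_2\sim_\qq M$, where $H_1,H_2$ are effective $\qq$-divisors and $H_1$ is ample. Then $U=X\setminus\supp H$ is affine. Put $R=\oo(U)$ and
\[
\deg f=\min\{s\geq0\mid \dv f+sH\geq0\},\qquad R_s=\{f\in R\mid \deg f\leq s\},
\]
with $0\in R_s$. Subvarieties are irreducible. If $Z$ is a subvariety of dimension $d\geq1$ meeting $U$, then $M|_Z$ is big and nef, so $M^d\cdot Z\geq1$. Moreover
\begin{equation}\label{growth}
\dim (R_s|_Z)\geq (M^d\cdot Z)\,s^d/d!-o(s^d).
\end{equation}
Indeed, by Fujita vanishing, for a fixed sufficiently divisible $q$ and all $k\geq 0$ the sections of $qH_1+kqH$ on $Z$ extend to $X$.

A \emph{valuation} will be a non-negative rational multiple of a divisorial valuation. We write $A(w)$ for its log discrepancy, and $\val_y$ for the set of valuations whose closed center contains the point $y\in U$. The zero valuation has center $X$.

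\begin{theorem}\label{isolate}
Let $\Gamma=\{x_1,\dots,x_r\}\subset U$, and let $b_1,\dots,b_n$ be positive numbers such that
\[
\#(Z\cap\Gamma)\leq b_1\cdots b_d\,(M^d\cdot Z)
\]
for every subvariety $Z$ of dimension $d\geq1$. Let $t>b_1+\dots+b_n$. Then there are $0\neq f\in R$ and $c\in\qq_{>0}$ with $c\deg f<t$ such that:
\begin{enumerate}
\item each $x_i$ is the center of a valuation $v_i$ with $c\,v_i(f)\geq A(v_i)$;
\item $(U,c\dv f)$ is log canonical at some point of $\Gamma$.
\end{enumerate}
\end{theorem}

We need three lemmas. For nonzero $f_1,\dots,f_N\in R$ let
\[
P_y=\Bigl\{p\in\rr^N_{\geq0}\Bigm| \bigl(U,\textstyle\sum p_j\dv f_j\bigr)\text{ is log canonical at }y\Bigr\}.
\]

\begin{lemma}\label{dual}
Let $\lambda\in\qq^N_{\geq0}$ and $a\in\qq_{\geq0}$. Put $\fc=(f_j^{q/\lambda_j}\mid\lambda_j>0)$, with $q$ sufficiently divisible. The following are equivalent:
\begin{enumerate}
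\item there is $w\in\val_y$ with $A(w)\leq a$ and $w(f_j)\geq\lambda_j$ for all $j$;
\item $\sum\lambda_jp_j\leq a$ for all $p\in P_y$;
\item $\lct_y(\fc)\leq a/q$.
\end{enumerate}
The condition is closed when $y$ and the $f_j$ vary in an algebraic family.
\end{lemma}
\begin{proof}
We may assume $\lambda\neq0$. Clearly (1) implies (2). If (3) holds, a divisor computing the threshold, scaled so that $w(\fc)=q$, gives (1). If (3) fails, then $\jj(\fc^c)$ is trivial at $y$ for some $c>a/q$. The summation formula \cite[Corollary 2]{JM} says that
\[
\jj\bigl((\fc_1+\dots+\fc_k)^c\bigr)=\sum_{c_1+\dots+c_k=c}\jj(\fc_1^{c_1}\cdots\fc_k^{c_k}).
\]
Apply it to the given generators of $\fc$. One summand is trivial at $y$, and it gives $p\in P_y$ with $\sum\lambda_jp_j=cq>a$. So (2) fails. The last assertion is the semicontinuity of log canonical thresholds \cite[Section 9.5.D]{Laz}.
\end{proof}

For $\by\in U^r$ put $\val_\by=\prod\val_{y_i}$, and for $\bw=(w_1,\dots,w_r)\in\val_\by$ put
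\[
\bw(f)=\min_i w_i(f),\qquad A(\bw)=\max_i A(w_i).
\]
Both $\bw$ and $\deg$ filter every finite-dimensional subspace of $R$. A basis is \emph{adapted} to a filtration if every step is spanned by basis vectors. Any two filtrations have a common adapted basis. We write $\bx=(x_1,\dots,x_r)$.

\begin{definition}
A \emph{system} is a finite formal sum $S=\sum c_\alpha V_\alpha$, where $c_\alpha\in\qq_{\geq0}$ and the $V_\alpha$ are nonzero finite-dimensional subspaces of the ideal $I_\Gamma\subset R$. A \emph{basis} of $S$ is a list $f_1,\dots,f_N$ made of one basis of each $V_\alpha$. Its \emph{weight vector} $p$ has $p_j=c_\alpha$ when $f_j$ comes from $V_\alpha$. Set
\[
S(\bw)=\max\sum p_j\bw(f_j),\qquad \deg S=\min\sum p_j\deg f_j,
\]
where the extrema are over all bases. They are attained by adapted bases. We call $S$ \emph{log canonical} if $S(\bw)\leq A(\bw)$ for all $\bw\in\val_\bx$, and we call $\bw$ \emph{tight} if equality holds.
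\end{definition}

For a basis of $S$, let $P$ be the convex hull of $P_{x_1}\cup\dots\cup P_{x_r}$.

\begin{lemma}\label{systems}
Let $S$ be a system.
\begin{enumerate}
\item Given $\bv,\bw\in\val_\by$ and a finite set $F\subset R\setminus 0$, there is $\bu\in\val_\by$ with $u_i\geq v_i+w_i$ on $F$ for all $i$, and
\[
(A-S)(\bu)\leq(A-S)(\bv)+(A-S)(\bw).
\]
\item $S$ is log canonical if and only if $p\in P$ for every basis.
\item Let $S$ be log canonical and let $0\neq V\subset I_\Gamma$ be finite-dimensional. Then there is $c\in\qq_{\geq0}$ such that $S+cV$ is log canonical and has a tight $\bw\in\val_\bx$ with $\bw(f)>0$ for some $0\neq f\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Enlarge $F$ so that it contains a basis of $S$ adapted to both $\bv$ and $\bw$. Condition (2) of Lemma \ref{dual} is additive in $(\lambda,a)$. So there are $u_i\in\val_{y_i}$ with $u_i\geq v_i+w_i$ on $F$ and $A(u_i)\leq A(v_i)+A(w_i)$. Then $A(\bu)\leq A(\bv)+A(\bw)$ and $S(\bu)\geq S(\bv)+S(\bw)$.

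(2) The $f_j$ vanish on $\Gamma$, so $P$ is a compact rational polytope. It contains a neighborhood of $0$ in $\rr^N_{\geq0}$ and is stable under decreasing coordinates. Hence it is cut out in $\rr^N_{\geq0}$ by finitely many inequalities $\sum\lambda_jp_j\leq1$ with $\lambda\in\qq^N_{\geq0}$. For each of them Lemma \ref{dual} gives $\bw\in\val_\bx$ with $A(\bw)\leq1$ and $\bw(f_j)\geq\lambda_j$. Conversely, $\sum\bw(f_j)p_j\leq A(\bw)$ holds on $P$ for every $\bw\in\val_\bx$.

(3) As the basis of $S+cV$ varies, only finitely many polytopes $P$ occur. This follows from Noetherian induction, since a log resolution of a family restricts to log resolutions of the general members, with constant numerical data. For each $P$ take the largest $c$ for which the weight vector lies in $P$, and let $c$ be the least of these numbers. For a basis attaining it, some defining inequality of $P$ is an equality and has a positive coefficient at a vector of $V$. The corresponding $\bw$ works.
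\end{proof}

\begin{lemma}\label{special}
Fix a system $S$, nonconstant $z_1,\dots,z_n\in R$, positive rational numbers $b_j$ and a real number $e$. Consider the following condition on $\by\in U^r$: there is $\bw\in\val_\by$ with
\begin{equation}\label{deficit}
w_i\bigl(z_j-z_j(y_i)\bigr)\geq b_j\ \text{ for all } i,j,\qquad (A-S)(\bw)\leq e.
\end{equation}
If it holds on a dense open subset of a subvariety $Y\subset U^r$, it holds on all of $Y$.
\end{lemma}
\begin{proof}
Take non-negative rational data $(a,\lambda)$ with $a-\sum p_j\lambda_j\leq e$, where $\lambda$ is non-increasing along each $V_\alpha$. Consider the pairs formed by a point $\by$ and a basis of $S$ for which some $\bw\in\val_\by$ satisfies $A(\bw)\leq a$, $\bw(f_j)\geq\lambda_j$ and the first part of \eqref{deficit}. By Lemma \ref{dual} this is a closed condition. It depends only on $\by$ and on the complete flags of the $V_\alpha$ defined by the basis. Flag varieties are proper, so the projection to $U^r$ is closed. Thus \eqref{deficit} defines a countable union of closed sets. Since $\cc$ is uncountable, one of them contains $Y$.
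\end{proof}

\begin{proof}[Proof of Theorem \ref{isolate}]
Increase the $b_j$ slightly, so that they are rational, the hypothesis is strict for every $Z$ meeting $\Gamma$, and still $\sum b_j<t$.

\emph{Step 1: cutting down the centers.} We construct log canonical systems $S$, each with a tight $\bv\in\val_\bx$, starting from $S=0$ and $\bv=0$. Let $Z_i$ be the center of $v_i$. Suppose that the $Z_i$ are not all points. Let $Z$ be one of maximal dimension $d$, and put $J=\{i\mid Z_i=Z\}$. Choose $g\in I_\Gamma$ vanishing on $Z_i$ for all $i\notin J$, but not on $Z$.

Choose $h_1,h_2,\ldots\in R$ linearly independent on $Z$, each of least possible degree. Let $\tau_1\leq\tau_2\leq\cdots$ list the numbers $b_1\alpha_1+\dots+b_d\alpha_d$ for $(i,\alpha)\in J\times\nn^d$. By \eqref{growth} and a count of lattice points,
\[
\deg h_k\leq(1+o(1))\Bigl(\frac{d!\,k}{M^d\cdot Z}\Bigr)^{1/d},\qquad
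\tau_k=(1+o(1))\Bigl(\frac{d!\,k\,b_1\cdots b_d}{\#J}\Bigr)^{1/d}.
\]
Since $\#J<b_1\cdots b_d(M^d\cdot Z)$, for large $k$ the space $V=\langle gh_1,\dots,gh_k\rangle$ satisfies
\begin{equation}\label{degV}
\deg V\leq\tau_1+\dots+\tau_k.
\end{equation}
No nonzero element of $V$ vanishes on $Z$.

Take $S'=S+cV$ and $\bw$ from Lemma \ref{systems}(3). Since $S'$ is log canonical and $S'(\bv)\geq S(\bv)$, the tuple $\bv$ is tight for $S'$ too. Apply Lemma \ref{systems}(1) to $S'$, $\bv$ and $\bw$, where $F$ contains generators of the ideals of the $Z_i$ and an element of $V$ on which $\bw$ is positive. We obtain a tight $\bv'$ whose centers lie in the $Z_i$, strictly for $i\in J$. Replace $(S,\bv)$ by $(S',\bv')$. After finitely many steps all centers are points.

\emph{Step 2: the degree.} Choose $z_1,\dots,z_n\in R$ such that $z_1,\dots,z_d$ are algebraically independent on each of the finitely many $Z$ above, where $d=\dim Z$. General linear combinations of generators of $R$ will do. We claim that at every stage \eqref{deficit} holds on $Y=\prod(Z_i\cap U)$, with $e=\sum b_j-\deg S$.

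At the start $Y=U^r$. At a general $\by$ take the monomial valuations with weights $b_j$ in the coordinates $z_j-z_j(y_i)$, and apply Lemma \ref{special}.

Assume the claim for $(S,\bv)$. Let $\by\in Y$ be general and let $\bw$ satisfy \eqref{deficit}. For $i\in J$ the variety $Z$ is smooth at $y_i$, with coordinates $z_j-z_j(y_i)$, $j\leq d$. Let $\mu_i$ be the monomial valuation of $\oo_{Z,y_i}$ with weights $b_1,\dots,b_d$. Counting linear conditions, we find a basis $f_1,\dots,f_k$ of $V$ with $\mu_i(f_a|_Z)\geq\tau_a$ for all $a$ and all $i\in J$. So in $\oo_{X,y_i}$ the function $f_a$ lies in the ideal generated by $I_Z$ and by monomials of weight at least $\tau_a$. For $i\notin J$ it lies in $I_{Z_i}$.

We have $\bv\in\val_\by$, because $y_i\in Z_i$. Apply Lemma \ref{systems}(1) to $S$, $\bw$ and a large multiple of $\bv$, where $F$ contains the $z_j-z_j(y_i)$ and generators of the $I_{Z_i}$. As $\bv$ is tight, the resulting $\bu$ still satisfies \eqref{deficit}. Also $u_i(I_{Z_i})\geq\tau_k$ for all $i$. Therefore $\bu(f_a)\geq\tau_a$ for all $a$, and \eqref{degV} gives
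\[
(A-S')(\bu)\leq\sum b_j-\deg S-c\deg V=\sum b_j-\deg S'.
\]
By Lemma \ref{special} the condition for $S'$ holds on all of $Y$, which contains the product of the new centers. This proves the claim. Taking $\by=\bx$ and using that $S$ is log canonical, we get $\deg S\leq\sum b_j<t$ at every stage.

\emph{Step 3: the divisor.} Let $(S,\bv)$ be the last pair, and take a basis $(f_j)$ of $S$ adapted to $\bv$ and to $\deg$. By Lemma \ref{systems}(2), $p$ is a convex combination $\sum\theta_ip^i$ of rational points $p^i\in P_{x_i}$. We have $\sum_jp^i_j\bv(f_j)\leq A(\bv)$ for each $i$. Since $\bv$ is tight, equality holds whenever $\theta_i>0$. For one such $i$ we also have $\sum_jp^i_j\deg f_j\leq\deg S$. Take $f=\prod f_j^{p^i_j/c}$, with $1/c$ a sufficiently divisible integer.
\end{proof}

\section{Interpolation at very general points}\label{interp}
Let $\delta$ be as in Theorem \ref{main}. Fix algebraically independent $\zeta_1,\dots,\zeta_n\in R$, and a countable field $k_0\subset\cc$ over which $X$, $H$ and the $\zeta_j$ are defined. Let $X^\circ\subset U$ be the complement of a countable union of proper closed subsets, chosen so that for every $y\in X^\circ$:
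\begin{itemize}
\item $\zeta=(\zeta_1,\dots,\zeta_n)$ is \'etale at $y$;
\item the numbers $\zeta_j(y)$ are algebraically independent over $k_0$;
\item every curve through $y$ has $M$-degree at least $\delta$.
\end{itemize}
For an integer $l\geq1$ put
\[
t_l=n+\delta-1+l/\delta.
\]

We use two facts on test ideals of smooth varieties. First, for a fixed ideal $\fc$ and exponent $c$, the ideal $\jj(\fc^c)$ reduces to $\tau(\fc^c)$ at all closed points of a dense open subset of the base of a model \cite[Theorem 6.8]{HY}. Second, in characteristic $p$ let $\fc^{[1/p]}$ be the smallest ideal $I$ with $\fc\subset I^{[p]}$. Then $(\fc^{\lceil cp\rceil})^{[1/p]}\subset\tau(\fc^c)$, and $\tau(f^{a/p})=(f^a)^{[1/p]}$ for a function $f$ and $a\in\nn$, see \cite[Section 2]{BMS}.

\begin{proposition}\label{cube}
Let $y_1,\dots,y_l\in X^\circ$ be distinct, and let $z_{i1},\dots,z_{in}\in R$ be local coordinates centered at $y_i$. Then for all large integers $q$ the map
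\[
R_{t_lq}\longrightarrow\bigoplus_{i=1}^l\oo_{X,y_i}/(z_{i1}^q,\dots,z_{in}^q)
\]
is surjective.
\end{proposition}
\begin{proof}
Fix $t$ with $t_l-1<t<t_l$. The ratio of consecutive primes tends to $1$. So it is enough to prove that $R_{tp}$ surjects onto $\bigoplus\oo_{X,y_i}/(z_{i1}^p,\dots,z_{in}^p)$ for all large primes $p$.

\emph{Step 1: data in characteristic zero.} Theorem \ref{isolate} applies to every subset of the $y_i$, with $b=(l/\delta,\delta,1,\dots,1)$. Apply it, remove a point where the divisor is log canonical, and repeat. After renumbering, for each $i$ we have $f$ and $c$ as in that theorem for the set $\{y_1,\dots,y_i\}$, with $c\dv f$ log canonical at $y_i$. We suppress the index $i$ on these and the following data.

Let $I$ be the ideal of $\{y_1,\dots,y_i\}$. Choose $g\in R$ vanishing at $y_1,\dots,y_{i-1}$ but not at $y_i$, and let $e$ bound the degrees of $g$ and of the $z_{ij}$. Choose an integer $a>0$ with $c(\deg f+2e/a)<t$, and then rational numbers $c'<c''<c$ close to $c$. By Theorem \ref{isolate},
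\begin{equation}\label{two}
\jj\bigl((f^aI)^{c'/a}\bigr)\subset I,\qquad \jj(f^{c''})\text{ is trivial at }y_i.
\end{equation}

\emph{Step 2: the model.} Take $s$ such that $R_s$ contains all the $f$, $g$ and $z_{ij}$. Fix a basis $\mathcal B$ of $R_s$ which is defined over $k_0$ and adapted to $\deg$. Choose a finitely generated ring $B_0\subset k_0$ over which $U$ has a smooth affine model carrying $\zeta$ and $\mathcal B$. Choose a finitely generated ring $B$ with $B_0\subset B\subset\cc$ over which the data of Step 1, and their expressions in $\mathcal B$, are defined. After localizing $B$ we may assume the following:
\begin{itemize}
\item the $y_i$ are disjoint sections, along which $\zeta$ and $(z_{ij})_j$ are \'etale;
\item \eqref{two} holds for test ideals at all closed points of $\spec B$;
\item each map $\zeta\circ y_i:\spec B\to\mathbb A^n_{B_0}$ is smooth.
\end{itemize}
The last point is generic smoothness, since $y_i\in X^\circ$ makes the map dominant.

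Let $p$ be a large prime and $k=\overline{\mathbb F}_p$. Choose a homomorphism $B\to k$, and let $W$ be a component of $\spec(B\otimes_{B_0}k)$. It is a smooth $k$-variety. Let $\bar R$ be the reduction of $R$ along $B_0\to k$. Let $\bar V\subset\bar R$ be the $k$-span of the products of elements of $\mathcal B$ whose degrees add up to at most $tp$. Put
\[
Q_i=(\oo_W\otimes_k\bar R)/I_{y_i}^{[p]}.
\]
This is a free $\oo_W$-module on the monomials $(\zeta-\zeta(y_i))^\alpha$ with $0\leq\alpha_j<p$. The monomial with all exponents $p-1$ spans the socle of each fiber.

\emph{Step 3: the socle.} Fix $i$ and a closed point of $W$, and put $h=\lceil c'p/a\rceil$. For large $p$ we have $ah\leq c''p$, so \eqref{two} gives
\[
f^{ah}I^h\subset I^{[p]},\qquad f^{ah}\notin\fm_{y_i}^{[p]}.
\]
Hence $f^{ah}g^h$ is zero in the fibers of $Q_1,\dots,Q_{i-1}$. In the fiber of $Q_i$ it is nonzero and is killed by $\fm_{y_i}^h$. Its product with a suitable monomial of degree less than $h$ in the $z_{ij}$ therefore spans the socle. This product lies in $\bar V$, because $h(a\deg f+2e)\leq tp$ for large $p$.

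\emph{Step 4: differentiation.} Shrink $W$ so that the image $G_i$ of $\oo_W\otimes\bar V$ in $Q_1\oplus\dots\oplus Q_i$ is a subbundle. By Step 3 it contains the element $\prod_j(\zeta_j-\zeta_j(y_i))^{p-1}$ of $Q_i$. Vector fields on $W$ act on $\oo_W\otimes\bar R$ through the first factor. They preserve $\oo_W\otimes\bar V$ and every Frobenius power of an ideal, so they preserve $G_i$. Since $\zeta\circ y_i$ is smooth, there are vector fields $\partial_1,\dots,\partial_n$ on $W$ dual to the differentials of the $\zeta_j(y_i)$. Applying them repeatedly produces every basis monomial of $Q_i$, up to a nonzero scalar. So $Q_i\subset G_i$, and by induction $G_l=Q_1\oplus\dots\oplus Q_l$.

Taylor expansion of our products in the coordinates $z_{ij}$, modulo the $z_{ij}^p$, is given by a matrix over $B$. We have shown that it has rank $lp^n$ at a point of $\spec B$ of characteristic $p$. So it has rank $lp^n$ over $\cc$.
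\end{proof}

The next estimate measures the conditions imposed by a valuation whose center contains a curve.

\begin{proposition}\label{count}
Let $v$ be a nonzero valuation with $A(v)\leq n+1$, whose center contains a curve $Z$ meeting $X^\circ$. Fix $T>0$ and $l\geq1$, and put $\theta=e^{-T/q}$. For any bases $\mathcal B_q$ of $R_{t_lq}$,
\[
\liminf_{q\to\infty}\ (1-\theta)^n\sum_{f\in\mathcal B_q}\theta^{v(f)}\ \geq\ lT\,e^{n-1-A(v)}\bigl(1-n^{3/2}e^{-T/2}\bigr).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: slices.} Choose $l$ smooth points of $Z$ in $X^\circ$. At each take coordinates $u,z_1,\dots,z_{n-1}\in R$ in which $Z=\{z=0\}$. Apply Proposition \ref{cube}, and deform the equation $u^q=0$ to $u^q=\epsilon$. Surjectivity is an open condition. We obtain $lq$ smooth hypersurface germs $F_j$ at points of $Z$, each with coordinates $z_1,\dots,z_{n-1}$, such that
\begin{equation}\label{slices}
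R_{t_lq}\longrightarrow\bigoplus_{j=1}^{lq}\oo_{F_j}/(z_1^q,\dots,z_{n-1}^q)\quad\text{is surjective.}
\end{equation}

\emph{Step 2: a linear bound for $v$.} Fix $j$. If $f\in R$ and $f|_{F_j}\neq0$, let $\alpha(f)\in\nn^{n-1}$ be the lowest exponent of $f|_{F_j}$ in the degree-lexicographic order. The log canonical threshold does not increase under restriction to $F_j$, nor under degeneration to the initial monomial. Hence $v(f)\leq A(v)\max_a\alpha_a(f)$. Both $v$ and $\alpha$ are additive on products. So the convex cone spanned by the vectors $(\alpha(f),v(f))$ misses the open convex set
\[
\{(\alpha,\mu)\in\rr^{n-1}\times\rr\mid \alpha_a<1\text{ for all }a,\ \mu>A(v)\}.
\]
A separating hyperplane gives $b^j\in\rr^{n-1}_{\geq0}$ with
\[
v(f)\leq b^j\cdot\alpha(f),\qquad |b^j|\leq A(v),
\]
where $|\cdot|$ is the sum of the coordinates. Increase $b^j$ so that $|b^j|=A(v)$.

\emph{Step 3: initial terms.} Order the pairs $(j,\alpha)$ by $|\alpha|$, then by $j$, then lexicographically. Let $\Sigma$ be the set of lowest terms of the nonzero images of $R_{t_lq}$ in $\bigoplus\oo_{F_j}$. A function with lowest term $(j,\alpha)$ has $v\leq b^j\cdot\alpha$. So the codimension of $\{v\geq\mu\}$ in $R_{t_lq}$ is at least the number of $(j,\alpha)\in\Sigma$ with $b^j\cdot\alpha<\mu$. At least that many members of $\mathcal B_q$ have $v<\mu$. This holds for every $\mu$, hence
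\begin{equation}\label{sigma}
\sum_{f\in\mathcal B_q}\theta^{v(f)}\geq\sum_{(j,\alpha)\in\Sigma}\theta^{\,b^j\cdot\alpha}.
\end{equation}

Give the pair $(j,\alpha)$ the probability $(lq)^{-1}(1-\theta)^{n-1}\theta^{|\alpha|}$. By \eqref{slices}, for each $k$ the set $\Sigma$ has at least as many elements with $|\alpha|\leq k$ as the set of pairs with all $\alpha_a<q$. The probabilities decrease with $|\alpha|$. So the complement of $\Sigma$ has probability
\[
\eta\leq1-(1-\theta^q)^{n-1}\leq(n-1)e^{-T}.
\]

\emph{Step 4: the estimate.} Put $Y=\frac Tq\sum_a(1-b^j_a)\alpha_a$. The right side of \eqref{sigma} equals $lq(1-\theta)^{1-n}\,\mathbb E[1_\Sigma e^Y]$. The variables $T\alpha_a/q$ are independent of each other and of $j$. They are scaled geometric variables, with variance at most $1$ and common mean tending to $1$. So the mean of $Y$ given $j$ does not depend on $j$, and it tends to $n-1-A(v)$. Moreover
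\[
\operatorname{Var}Y\leq\max_j\sum_a(1-b^j_a)^2\leq n-2+(A(v)-1)^2\leq n^2+n-2.
\]
Write $Y_0=Y-\mathbb EY$. By the Cauchy--Schwarz inequality,
\[
\mathbb E[1_\Sigma e^{Y_0}]\geq\mathbb E[1_\Sigma(1+Y_0)]\geq1-\sqrt{\eta(n^2+n-1)}\geq1-n^{3/2}e^{-T/2}.
\]
Since $q(1-\theta)\to T$, the result follows.
\end{proof}

\section{Pluriadjoint maps}\label{adj}
Smoothability enters only through the following lemma.

\begin{lemma}\label{limit}
Let $\xi\subset U$ be smoothable of length $r\geq1$. There are ideals $R=\fa_0\supset\fa_1\supset\cdots$ with $\fa_i\fa_j\subset\fa_{i+j}$ and $\bigcap\fa_j=0$, such that:
\begin{enumerate}
\item $\dim R/\fa_j=r\binom{n+j-1}{n}$;
\item $\jj(f^{1/k})\subset I_\xi$ for all $k\geq1$ and $0\neq f\in\fa_{nk}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Xi\subset U\times C$ be finite and flat over a smooth affine curve, with fiber $\xi$ over $0\in C$ and all other fibers reduced. Then $\Xi$ is reduced. Let $\Xi_j$ be the closure of the subscheme defined by $I_\Xi^j$ over $C\setminus0$, and let $\fa_j$ be the ideal of its fiber over $0$. Flatness gives (1), and multiplicativity is clear. After a base change $\Xi$ contains a section, through a point $x\in\xi$ say. Then $\fa_j\subset\fm_x^j$, so $\bigcap\fa_j=0$.

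An element $f\in\fa_{nk}$ lifts to a function $\tilde f$ with multiplicity at least $nk$ along each component of $\Xi$. These components have codimension $n$, so $\jj(\tilde f^{1/k})\subset I_\Xi$. The restriction theorem \cite[Theorem 9.5.1]{Laz} gives (2).
\end{proof}

\begin{theorem}\label{scheme}
Let $\xi$ be a smoothable subscheme of length $r$ supported in $X^\circ$, and let $t>(n+r)/\delta+3(n+\delta)\log(n+r)$ be rational. Then there is an effective $\qq$-divisor $D\sim_\qq tM$ such that $\jj(D)\subset I_\xi$ and every point of $\xi$ is isolated in the non-klt locus of $(X,D)$.
\end{theorem}
\begin{proof}
Take the ideals of Lemma \ref{limit}, and put $\lambda(f)=\max\{j\mid f\in\fa_j\}$. The ideals $\fb_k\subset R$ generated by $R_{tk}\cap\fa_{nk}$ form a graded sequence.

Suppose that some $\fb_k$ is nonzero and that the zero set of the asymptotic multiplier ideal $\jj(\fb_\bullet)$ contains no curve meeting $\xi$. For sufficiently divisible $k$ and general $f\in R_{tk}\cap\fa_{nk}$ we have $\jj(f^{1/k})=\jj(\fb_\bullet)$ on $U$. Then $D=\frac1k\dv f+tH$ works.

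We may therefore assume that there is a curve $Z$ meeting $\xi$ with $\jj(\fb_k^{1/k})\subset I_Z$ whenever $\fb_k\neq0$. We derive a contradiction.

\emph{Step 1.} We claim that for each $0<\epsilon<1$ there are $\beta>0$ and a nonzero valuation $v$, with center containing $Z$, such that
\begin{equation}\label{dominate}
\lambda(f)\leq v(f)+\beta\deg f\quad\text{for all }0\neq f\in R,\qquad A(v)+\beta t\leq n+\epsilon.
\end{equation}

Let $h$ be a large integer. Choose $k$ with $\jj(\fb_\bullet^h)=\jj(\fb_k^{h/k})$. There is a valuation $w$ with center containing $Z$, such that $A(w)=1$ and $w(\fb_k)\geq k$. Then $w(\jj(\fb_\bullet^h))\geq h-1$. Subadditivity \cite[Theorem 11.2.3]{Laz} gives $\fb_j^h\subset\jj(\fb_\bullet^h)^j$, so
\[
w(\fb_j)\geq j(1-1/h)\quad\text{for all }j.
\]
If all the $\fb_j$ vanish, this holds for any $w$ with center $Z$ and $A(w)=1$.

Taking products of functions, we see that the convex cone spanned by the vectors $(\deg f,\lambda(f),w(f))$ misses the open convex set
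\[
\{(s,\lambda,\mu)\mid s<t,\ \lambda>n,\ \mu<1-1/h\}.
\]
So there is a nonzero triple $(\beta,a,\gamma)$ of non-negative numbers with $a\lambda\leq\beta\deg+\gamma w$ on $R\setminus 0$ and $\beta t+\gamma(1-1/h)\leq an$. The second inequality forces $a>0$, and we normalize $a=1$. Increase $\beta$ and $\gamma$ slightly to positive rational numbers. For $h$ large, $v=\gamma w$ satisfies \eqref{dominate}.

\emph{Step 2.} Put $T=3\log(n+r)$, $\theta=e^{-T/q}$ and $\rho_l=e^{-\beta Tt_l}$. Fix $l_0$, and let $\mathcal B$ be a basis of $R_{t_{l_0}q}$ adapted to $\lambda$ and to $\deg$. By Lemma \ref{limit}(1),
\[
\sum_{f\in\mathcal B}\theta^{\lambda(f)}\leq\sum_{j\geq0}\theta^j\dim(\fa_j/\fa_{j+1})=\frac{r}{(1-\theta)^n}.
\]
On the other hand, \eqref{dominate} gives
\[
\sum_{f\in\mathcal B}\theta^{\lambda(f)}\geq\sum_{f\in\mathcal B}\theta^{\beta\deg f}\theta^{v(f)}
\geq\sum_{l=1}^{l_0}(\rho_l-\rho_{l+1})\sum_{f\in\mathcal B\cap R_{t_lq}}\theta^{v(f)}.
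\]
Each $\mathcal B\cap R_{t_lq}$ is a basis of $R_{t_lq}$, so Proposition \ref{count} applies. Our choice of $T$ gives $1-n^{3/2}e^{-T/2}\geq r/(n+r)$. Letting $q\to\infty$ and then $l_0\to\infty$, we obtain
\[
n+r\geq Te^{n-1-A(v)}\sum_{l\geq1}l(\rho_l-\rho_{l+1})
=\frac{Te^{n-1-A(v)}\rho_1}{1-e^{-\beta T/\delta}}
\geq\frac{\delta}{\beta}\,e^{\beta(t-Tt_1)-1-\epsilon}.
\]
Since $e^{x-1}\geq x$, the right side is at least $e^{-\epsilon}\delta(t-Tt_1)$. Let $\epsilon\to0$ and recall that $t_1\leq n+\delta$. We find $t\leq(n+r)/\delta+(n+\delta)T$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{reduced}]
For $n=1$ both follow from Riemann--Roch, so let $n\geq2$. Put $L=\lceil K_X+E+mM\rceil$, and choose a rational $m'<m$ which still satisfies the required inequality. Since $M$ is big, we can write
\[
L=K_X+G+m'M+\tfrac1q\dv\varphi
\]
with $G\geq0$ and $\varphi$ a rational function. On a resolution $\pi:X'\to X$ put
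\[
L'=\bigl\lceil K_{X'}+\pi_*^{-1}G+m'\pi^*M+\tfrac1q\dv\varphi\bigr\rceil.
\]
Then $\pi_*L'=L$, so sections of $L'$ are sections of $L$. We may thus assume that $X$ is smooth and $L\sim_\qq K_X+G+m'M$ with $G\geq0$.

Let $D\sim_\qq tM$ be effective with $t<m'$. By Nadel vanishing \cite[Theorem 9.4.8]{Laz},
\begin{equation}\label{nadel}
H^0(X,L)\longrightarrow H^0\bigl(X,L\otimes\oo_X/\jj(G+D)\bigr)\quad\text{is surjective.}
\end{equation}

\emph{Theorem \ref{reduced}.} Let $\Gamma\subset U\setminus\supp G$ have at most $r$ points. Apply Theorem \ref{isolate} with $b=(r,1,\dots,1)$ and $t=m'$, and let $x\in\Gamma$ be a point where $c\dv f$ is log canonical. Let $g$ be a general linear combination of generators of $I_\Gamma$. For rational $0<\epsilon\ll\eta\ll1$ put
\[
D=(1-\epsilon)c\dv f+\eta\dv g+(c\deg f+\eta\deg g)H.
\]
The valuations $v_i$ show that $D$ is not klt at any point of $\Gamma$. By Bertini's theorem it is klt on a punctured neighborhood of $x$. So \eqref{nadel} gives a section which vanishes on $\Gamma\setminus\{x\}$ and not at $x$. By induction on $\#\Gamma$, the series separates $\Gamma$.

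\emph{Theorem \ref{main}.} The bound increases with $r$, so it is enough to treat length exactly $r$. By Theorem \ref{scheme} and \eqref{nadel}, the series $|L|$ separates every smoothable subscheme of length $r$ supported in $X^\circ\setminus\supp G$. The smoothable subschemes which are not separated form a closed subset of the Hilbert scheme. Their ordered supports form a closed subset $F\subset X^r$ which is disjoint from $(X^\circ\setminus\supp G)^r$. If a component of $F$ dominated all $r$ factors, its very general point would lie in the latter set. So every component has a projection whose image is a proper closed subset of $X$. The complement of these finitely many images is the required open set.
\end{proof}

\begin{remark}\label{three}
Suppose that $|L|$ does not separate $\xi$. Then a nonzero functional on $\oo_\xi\simeq L|_\xi$ kills all global sections. The largest ideal in its kernel defines a Gorenstein subscheme of $\xi$ which is not separated. Finite Gorenstein subschemes of smooth varieties of dimension at most three are smoothable \cite{Kle}. So for $n\leq3$ Theorem \ref{main} holds for all subschemes of length at most $r$.
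\end{remark}

For pluriadjoint series we allow a pseudo-effective threshold, as in \cite[Section 3]{DC}.

\begin{corollary}\label{pluri}
Let $(X,\Delta)$ be a projective pair of dimension $n$, and let $M$ be a big and nef $\qq$-divisor with $\nu M$ Cartier. Assume that $K_X+\Delta+eM$ is pseudo-effective for a rational $0\leq e<1$. Let $m$ be a positive integer divisible by $\nu$, and put $L=\lceil m(K_X+\Delta+M)\rceil$.
\begin{enumerate}
\item If $(1-e)m>\nu(n+1)$, then $|L|$ is birational.
\item If $(1-e)m>\nu\bigl(n+r+3(n+1)\log(n+r)\bigr)$, then $|L|$ separates all smoothable subschemes of length at most $r$ of a dense open set.
\end{enumerate}
If $\lfloor m\Delta\rfloor\geq(m-1)\Delta$, the same holds for $L=\lfloor m(K_X+\Delta+M)\rfloor$.
\end{corollary}
\begin{proof}
In both cases $L=K_X+E+(m-(m-1)e)M$, where $E$ is the sum of $(m-1)(K_X+\Delta+eM)$ and an effective divisor. Apply Theorems \ref{reduced} and \ref{main} to $\nu M$, with $\delta=1$.
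\end{proof}

\section{Iitaka fibration}\label{iitaka}
Let $X\dashrightarrow Y$ be the Iitaka fibration, with general fiber $F$. Let $b$ be the least positive integer with $|bK_F|\neq\emptyset$. Let $N$ be the least common multiple of the integers $k$ for which Euler's function $\varphi(k)$ is at most the middle Betti number of a smooth model of the associated cover of $F$. On a suitable smooth model $Y$, the canonical bundle formula of Fujino and Mori \cite{FM} provides an effective $\qq$-divisor $B_Y$ and a nef $\qq$-divisor $M_Y$ with $bNM_Y$ integral. For $m$ divisible by $bN$ they satisfy
\[
H^0(X,mK_X)\simeq H^0\bigl(Y,\lfloor m(K_Y+B_Y+M_Y)\rfloor\bigr),\qquad\lfloor mB_Y\rfloor\geq(m-1)B_Y,
\]
where the isomorphism is induced by pull-back. See also \cite[Section 4]{DC}.

\begin{proof}[Proof of Theorem \ref{iit}]
Apply Corollary \ref{pluri} to $(Y,B_Y)$ and $M_Y$, with $\nu=bN$ and $e=0$.
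\end{proof}

If only $K_Y+B_Y+eM_Y$ is pseudo-effective for some rational $0<e<1$, the same proof gives both conclusions with the bounds divided by $1-e$.

\end{document}
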